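\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Hyperbolic spaces of least dimension]{Hyperbolic groups in hyperbolic spaces of least dimension}
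\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every non-elementary amenable hyperbolic locally compact group, the least dimension of a real hyperbolic space into which it embeds quasi-isometrically. For the complex and quaternionic hyperbolic $m$-spaces and the Cayley plane, this dimension is $2m+2$, $4m+4$ and $24$ respectively. For an arbitrary non-elementary hyperbolic group with $d$-dimensional boundary and for $n\ge 2d+1$, an embedding into real hyperbolic $(n+1)$-space exists exactly when $n$ exceeds the conformal dimension of the boundary. This rests on a version of Assouad's embedding theorem with a sharp bound on the dimension. Finally, we show that real hyperbolic $3$-space embeds quasi-isometrically into the complex hyperbolic plane.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{From amenable hyperbolic groups to real hyperbolic spaces}

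Bonk and Schramm~\cite{BoS} proved that a Gromov-hyperbolic geodesic space of bounded growth embeds quasi-isometrically into a real hyperbolic space $\Hy^{n+1}_\RR$ for some $n$. Their theorem applies to all hyperbolic locally compact groups, and in particular to the rank one symmetric spaces. The integer $n$ is supplied by Assouad's embedding theorem~\cite{As} and is in general very large. Lower bounds for $n$ come from the topology of the boundary and from Pansu's conformal dimension~\cite{Pa}; see~\cite{HMT} for analogous bounds for coarse embeddings. Our aim is to show that these lower bounds are attained. When the target is a product of trees, the corresponding problem was solved in~\cite{BDS}.

We begin with amenable groups, whose structure was determined by Caprace, Cornulier, Monod and Tessera~\cite{CCMT}. Let $N$ be a simply connected nilpotent Lie group with an automorphism $A$ all of whose eigenvalues have modulus greater than $1$, and let $q\ge1$ be an integer. We call
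\begin{equation}\label{eq:model}
\big(N\times(\ZZ/q\ZZ)(\!(u)\!)\big)\rtimes_\alpha\ZZ,\qquad \alpha(x,\omega)=(A^{-1}x,u\omega),
\end{equation}
a \textbf{model group}. By \cite[Theorem~7.3]{CCMT}, a non-elementary amenable hyperbolic locally compact group $G$ acts properly and cocompactly on the fibre product of a Heintze group $N\rtimes\RR$ and a $(q+1)$-regular tree. Some model group acts properly and cocompactly on the same space (see also~\cite{Co}), and is thus quasi-isometric to $G$. Let $\lambda$ be the least modulus of an eigenvalue of $A$, and set
$$p(G)=\frac{\log\big(q\,|\det A|\big)}{\log\lambda},$$
with $p(G)=0$ if $N$ is trivial. This is the exponent that governs the first $L^p$-cohomology of $G$, see~\cite{CT}.

\begin{thmintro}\label{thm:amen}
Let $G$ be a non-elementary amenable hyperbolic locally compact group and let $n\ge1$. Then $G$ embeds quasi-isometrically into $\Hy^{n+1}_\RR$ if and only if $n>p(G)$ or $G$ is quasi-isometric to $\Hy^{n+1}_\RR$.
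\end{thmintro}

The theorem covers all homogeneous manifolds of negative curvature. For the symmetric ones it reads as follows.

\begin{corintro}\label{cor:rankone}
Let $\KK$ denote the complex numbers, the quaternions or the octonions, and let $m\ge2$, with $m=2$ in the last case. Then $\Hy^m_\KK$ embeds quasi-isometrically into $\Hy^l_\RR$ if and only if $l\ge (m+1)\dim_\RR\KK$.
\end{corintro}

At the level of boundaries, the proof shows that if $(N,d)$ is a Carnot group of Hausdorff dimension $Q$ and $0<\beta<1$, then the snowflake $(N,d^\beta)$ has a bi-Lipschitz embedding into $\RR^n$ as soon as $n>Q/\beta$. For instance, the first Heisenberg group embeds into $\RR^5$ for all $4/5<\beta<1$. Naor and Neiman~\cite{NN} had shown that the dimension in Assouad's theorem can be kept bounded as $\beta\to1$, and Tao~\cite{Ta} obtained the optimal distortion in bounded dimension for the Heisenberg group. In codimension one, David and Toro~\cite{DT} embedded the snowflakes of $\RR^{n-1}$ into $\RR^n$ for $\beta$ close to $1$.

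\medskip
Here is the idea of the proof. A boundary embedding is obtained as a limit of smooth embeddings of $N$, each with a tubular neighbourhood into which the next one is folded. Comparing volumes gives an upper bound on the width of the next neighbourhood. The main point, Proposition~\ref{prop:crush}, is that this bound can be attained up to a constant factor, however large the amount of folding. The inequality $n>p(G)$ then leaves enough room to absorb the constant. The folds are related to the corrugations of Nash and Kuiper~\cite{Na,Ku}, and the first step in their construction is a form of Thurston's jiggling~\cite{Th}.

\subsection{Arbitrary hyperbolic groups}

For a hyperbolic locally compact group $G$, let $\Cdim(\bd G)$ be the \textbf{conformal dimension} of its boundary, defined as the infimum of the Assouad dimensions of the metrics that are quasisymmetrically equivalent to a visual metric. It is finite by~\cite{BoS}. A compact space of dimension $d$ need not embed topologically into a sphere of dimension less than $2d+1$. From that dimension on, conformal dimension is the only obstruction.

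\begin{thmintro}\label{thm:general}
Let $G$ be a non-elementary hyperbolic locally compact group whose boundary has topological dimension $d$, and let $n\ge2d+1$. Then $G$ embeds quasi-isometrically into $\Hy^{n+1}_\RR$ if and only if $n>\Cdim(\bd G)$.
\end{thmintro}

Discrete groups are of course included. If $\bd G$ is a Menger curve, as it is for generic finitely presented groups and for thick Fuchsian buildings, then $\bd G$ does not embed into the $2$-sphere. The least dimension of a real hyperbolic space containing $G$ quasi-isometrically is therefore
$$\max\big(4,\ \lfloor\Cdim(\bd G)\rfloor+2\big).$$
Theorem~\ref{thm:general} is deduced from a statement about metric spaces. The two dimensions occurring in it are recalled in Section~\ref{sec:snow}.

\begin{thmintro}\label{thm:assouad}
Let $(Z,d_Z)$ be a metric space of Assouad dimension $Q<\infty$ and Nagata dimension $d$, and let $0<\beta<1$. If $n>Q/\beta$ and $n\ge2d+1$, then $(Z,d_Z^\beta)$ has a bi-Lipschitz embedding into $\RR^n$.
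\end{thmintro}

The inequality $n\ge Q/\beta$ is necessary, and finite simplicial complexes show that $2d+1$ cannot be lowered in general. Like~\cite{NN}, the proof combines Assouad's sums over scales with the Lov\'asz local lemma. The strategy of first bounding a multiplicity and then using general position is taken from Gromov and Guth~\cite{GG}.

\subsection{Which real hyperbolic spaces lie in the complex hyperbolic plane?}

The proper totally geodesic subspaces of $\Hy^2_\CC$ have dimension at most $2$. Its boundary is modelled on the first Heisenberg group $\Heis$ with its Carnot--Carath\'eodory metric, in which no smooth surface is quasisymmetric to a piece of the Euclidean plane. Folding produces a fractal surface that is.

\begin{thmintro}\label{thm:CH2}
For some $0<\beta<1$, the snowflake $(\RR^2,|\cdot|^\beta)$ has a bi-Lipschitz embedding into $\Heis$. Consequently, $\Hy^l_\RR$ embeds quasi-isometrically into $\Hy^2_\CC$ if and only if $l\le3$.
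\end{thmintro}

The closest earlier construction that we know of is due to Wenger and Young~\cite{WY}. They build H\"older maps into $\Heis$ by composing dilated copies of one periodic map, as we do in Section~\ref{sec:heis}, but their maps are far from injective.

We do not know whether $\Hy^{2m-1}_\RR$ embeds quasi-isometrically into $\Hy^m_\CC$ for $m\ge3$. The range $n\le 2d$ for general non-amenable groups is also left open.

\subsection*{Organization of the paper}

Section~\ref{sec:pre} translates the problem to the boundary and proves the necessity of the conditions in Theorems~\ref{thm:amen} and~\ref{thm:general}. Theorems~\ref{thm:assouad} and~\ref{thm:general} are proved in Section~\ref{sec:snow}, which is not used afterwards. The folding construction occupies Section~\ref{sec:thick}. It is applied to amenable groups in Section~\ref{sec:amen} and to the complex hyperbolic plane in Section~\ref{sec:heis}.

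\section{Preliminaries on boundaries}\label{sec:pre}

We write $a\asymp b$ when the ratio $a/b$ lies between two positive constants.

\subsection{Mapping tori of contractions}

Let $\alpha$ be a contracting automorphism of a nontrivial locally compact group $H$. Choose a compact symmetric identity neighbourhood $V$ with $\alpha(V)\subseteq V$, and define the \textbf{level} of $z\in H$ by
$$\ell(z)=\sup\{j\in\ZZ:\ z\in\alpha^j(V)\}.$$
Another choice of $V$ changes $\ell$ by a bounded amount. Endow $H\rtimes_\alpha\ZZ$ with the word metric given by $V\cup\{\alpha^{\pm1}\}$. By \cite[\S4.3]{CCMT}, every element has a shortest expression $\alpha^{-i}v_1\cdots v_k\alpha^{i'}$ with $i,i'\ge0$, with $v_1,\dots,v_k\in V$, and with $k$ bounded. It follows that
\begin{equation}\label{eq:dist}
d(z\alpha^j,z'\alpha^{j'})=j+j'-2\min\big(j,j',\ell(z^{-1}z')\big)+O(1).
\end{equation}

If $H$ is $\RR^n$ or $\Heis$ and $\alpha$ is the dilation of ratio $1/\kappa<1$, then $\kappa^{-\ell(z^{-1}z')}$ is comparable to the Euclidean or Carnot--Carath\'eodory distance. In these cases $H\rtimes_\alpha\ZZ$ is quasi-isometric to $\Hy^{n+1}_\RR$ or $\Hy^2_\CC$ respectively.

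\begin{lem}\label{lem:extend}
Let $(H,\alpha)$ and $(H',\alpha')$ be two such pairs, with levels $\ell$ and $\ell'$. Suppose that a map $\Phi$ from an identity neighbourhood of $H$ to $H'$ satisfies
$$\ell'\big(\Phi(z)^{-1}\Phi(z')\big)=\ell(z^{-1}z')+O(1)\qquad(z\ne z').$$
Then there is a map with this property defined on all of $H$, and $H\rtimes_\alpha\ZZ$ embeds quasi-isometrically into $H'\rtimes_{\alpha'}\ZZ$.
\end{lem}

\begin{proof}
After a left translation we have $\Phi(1)=1$. The maps $\alpha'^{-i}\circ\Phi\circ\alpha^i$ satisfy the hypothesis with the same constant. At each point of $H$ they are eventually defined and stay in a compact set. Their pointwise limit along a non-principal ultrafilter is a map $\Phi_\infty\colon H\to H'$ with the required property. By~\eqref{eq:dist}, the map $z\alpha^j\mapsto\Phi_\infty(z)\alpha'^j$ changes distances by a bounded amount.
\end{proof}

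\subsection{The obstruction}

The two results of this subsection follow familiar lines, which go back to Pansu~\cite{Pa}.

\begin{prop}\label{prop:obstr}
Let $G$ be a non-elementary hyperbolic locally compact group with a quasi-isometric embedding $\Phi\colon G\to\Hy^{n+1}_\RR$. Then $\Cdim(\bd G)<n$ or $G$ is quasi-isometric to $\Hy^{n+1}_\RR$.
\end{prop}

\begin{proof}
The boundary map of $\Phi$ is a quasisymmetry onto a closed subset $\Lambda$ of $S^n$. Recall that $\Lambda$ is porous if, for some $c>0$, every ball of radius $r\le1$ contains a ball of radius $cr$ disjoint from $\Lambda$. Porous sets have Assouad dimension less than $n$ \cite[Theorem~5.2]{Lu}, so we may assume that $\Lambda$ is not porous.

There are then balls of radii $r_i$ in which $\Lambda$ is $(r_i/i)$-dense. Blowing up the concentric balls of radii $r_i/\sqrt i$ to a hemisphere, we find isometries $g_i$ of $\Hy^{n+1}_\RR$ such that $g_i\Lambda$ converges to $S^n$ in the Hausdorff distance. All geodesics with both ends in $\Lambda$ lie within some distance $D$ of $\Phi(G)$. Hence every point of $\Hy^{n+1}_\RR$ lies within $D+1$ of $g_i\Phi(G)$ for large $i$.

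Choose $h_i\in G$ such that $g_i\Phi(h_i)$ stays bounded. The maps $h\mapsto g_i\Phi(h_ih)$ are quasi-isometric embeddings with uniform constants. Restricted to a locally finite net of $G$, a subsequence converges pointwise to a quasi-isometric embedding with cobounded image.
\end{proof}

\begin{lem}\label{lem:lower}
Let $G$ be a model group with $N\ne1$. Then $\Cdim(\bd G)\ge p(G)$.
\end{lem}

\begin{proof}
Write $G=H\rtimes_\alpha\ZZ$ and $\Delta=q|\det A|$. The group $H$ is unimodular and $\alpha$ divides its Haar measure by $\Delta$. The rays $(z\alpha^j)_{j\ge0}$ define an embedding of $H$ into $\bd G$. By~\eqref{eq:dist}, a visual metric is comparable to a power of $e^{-\ell(z^{-1}z')}$ on each compact subset of $H$. Let $d'$ be a metric quasisymmetrically equivalent to a visual metric, and let $p$ exceed its Assouad dimension. Since $H$ contains an arc, we have $p>1$.

Choose a nonzero vector $v$ in the Lie algebra of $N$ with $|A^jv|=O(\lambda^j)$, and put $U=V\exp([0,1]v)$. For $j\ge0$, let $r_j(z)$ be the $d'$-diameter of $z\alpha^j(V)$. There is an integer $m=O(\lambda^j)$ with $\exp(v/m)\in\alpha^j(V)$. For some $c>0$ and all $z\in V$ we thus have
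$$c\le d'(z,z\exp v)\le\sum_{i=0}^{m-1}r_j\big(z\exp(iv/m)\big).$$
Integrating over $V$, we see that $\lambda^j\int_Ur_j$ is bounded below.

Now take a maximal family of points $z_i\in U$ such that the sets $z_i\alpha^j(V)$ are disjoint. The sets $z_i\alpha^j(V^2)$ cover $U$ and have measure $O(\Delta^{-j})$. By quasisymmetry, $r_j=O(r_j(z_i))$ on the $i$-th of them, and $r_j(z_i)=O(d'(z_i,z_k))$ for $k\ne i$. So for some $p'<p$, the number of indices $i$ with $2^{-l}\le r_j(z_i)<2^{1-l}$ is $O(2^{lp'})$. Hence $\sum_i r_j(z_i)^p=O(1)$ and $\int_Ur_j^p=O(\Delta^{-j})$. By H\"older's inequality, $\lambda^j\Delta^{-j/p}$ is bounded below, which means that $p\ge p(G)$.
\end{proof}

\section{Snowflakes of doubling spaces}\label{sec:snow}

The \textbf{Assouad dimension} of a metric space $Z$ is the infimum of the numbers $Q$ for which there is $C_0\ge1$ satisfying (i) below. The \textbf{Nagata dimension} is the least integer $d$ for which there is $C_0\ge1$ satisfying (ii).
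\begin{enumerate}[(i)]
\item For $0<r\le R$, an $r$-separated subset of a ball of radius $R$ has at most $C_0(R/r)^Q$ points.
\item For every $r>0$ there is a cover of $Z$ by sets of diameter at most $C_0r$ such that each set of diameter at most $r$ meets at most $d+1$ of them.
\end{enumerate}
Both conditions pass to subsets. To prove Theorem~\ref{thm:assouad} it suffices to embed the finite subsets of $Z$ with uniform constants, since one can then send a base point to $0$ and take an ultralimit.

In the next two subsections we therefore let $Z$ be a finite metric space satisfying (i) and (ii), where $0<Q<n\beta$, $0<\beta<1$ and $n\ge2d+1$. A \emph{constant} is a positive number depending only on $C_0,Q,d,n,\beta$, and $C$ denotes various constants. We say that $F\colon Z\to\RR^n$ has \textbf{multiplicity at most $M$ at scale $r$} if every $r$-separated set that $F$ maps into a ball of radius $r^\beta$ has at most $M$ points.

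\subsection{Reducing the multiplicity}

\begin{lem}\label{lem:spread}
There are constants $\Lambda$ and $M_0$ such that for every $M$ there is $0<\eps<1$ with the following property. If $\Lip F\le r^{\beta-1}$ and $F$ has multiplicity at most $M$ at scale $r$, then there is a map $F'$ of multiplicity at most $M_0$ at scale $\eps r$ such that
$$\|F'-F\|_\infty\le2r^\beta,\qquad \Lip F'\le\Lambda(\eps r)^{\beta-1}.$$
The number $\eps$ depends only on $M$ and $C_0,Q,d,n,\beta$.
\end{lem}

\begin{proof}
By scaling we may assume $r=1$. Let $L$ and $K$ be large constants, to be chosen in this order; the constants $C$ below do not depend on them. Set
$$\delta=\tfrac12(n\beta-Q),\qquad r_i=L^{-i},\qquad K_i=\max(C_0ML^{-i\delta},K).$$
Choose $T\ge1$ with $K_T=K$ and put $\eps=r_T$. Let $\mu$ be $\eps^Q$ times the counting measure of a maximal $\eps$-separated set $\mathcal N$. Balls of radius $\rho\ge\eps$ have measure at most $C_0\rho^Q$.

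We construct maps $F_0=F,F_1,\dots,F_T$ with $\|F_i-F_{i-1}\|_\infty\le r_{i-1}^\beta$, with $\Lip F_i\le\Lambda r_i^{\beta-1}$, and with
\begin{equation}\label{eq:mass}
\mu(F_i^{-1}B)\le K_ir_i^Q\quad\text{for every ball $B$ of radius }r_i^\beta.
\end{equation}
For $i=0$, the set $F^{-1}B$ is covered by $M$ unit balls, so~\eqref{eq:mass} holds.

Suppose $F_{i-1}$ is given. Let $v$ range over a maximal $r_i$-separated set, and let $(\varphi_v)$ be a partition of unity by $(C/r_i)$-Lipschitz functions supported in the balls $B(v,2r_i)$. At most $C$ of them are nonzero at each point. Let $\xi_v$ be independent random vectors, uniformly distributed in the unit ball of $\RR^n$, and set
$$F_i=F_{i-1}+r_{i-1}^\beta\sum_v\varphi_v\,\xi_v.$$
The added term is $C_1L^\beta r_i^{\beta-1}$-Lipschitz for some constant $C_1\ge1$ independent of $L$. We take $\Lambda=2C_1L^\beta$. The Lipschitz bound then propagates provided $L^{\beta-1}\le1/2$.

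Tile $\RR^n$ by half-open cubes $P$ of side $r_i^\beta$. To obtain~\eqref{eq:mass}, it suffices to avoid all the events
$$\mathcal E_P=\{\mu(F_i^{-1}P)>3^{-n}K_ir_i^Q\}.$$
The set $F_i^{-1}P$ is contained in the set $Z_P$ of points that $F_{i-1}$ maps within $r_{i-1}^\beta$ of $P$, and $\mu(Z_P)\le CK_{i-1}r_{i-1}^Q$. At each point $x$ some $\varphi_v$ is at least $1/C$, so $F_i(x)\in P$ with probability at most $CL^{-n\beta}$. Partition $Z$ into sets $D_v\subseteq B(v,r_i)$ and put
$$Y_v=\frac{\mu(D_v\cap F_i^{-1}P)}{C_0r_i^Q}\in[0,1].$$
Since $K_{i-1}\le L^\delta K_i$, the expectation of $\sum_vY_v$ is at most $CK_{i-1}L^{Q-n\beta}\le CK_iL^{-\delta}$.

Colour the points $v$ with at most $C$ colours so that points of the same colour are more than $6r_i$ apart. The variables $Y_v$ of each colour are independent. By Chernoff's inequality, a sum of independent $[0,1]$-valued variables with expectation at most $m$ exceeds $\tau$ with probability at most $(em/\tau)^\tau$. If $\mathcal E_P$ occurs, the sum over some colour exceeds $K_i/C$. Hence, for $L$ large,
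$$\mathbb P(\mathcal E_P)\le C(CL^{-\delta})^{K_i/C}\le C\,2^{-K/C}.$$

The event $\mathcal E_P$ depends only on those $\xi_v$ for which $\supp\varphi_v$ meets $Z_P$. The set $F_{i-1}(\supp\varphi_v)$ has diameter at most $4(\Lambda/L)r_{i-1}^\beta$, which is at most $r_{i-1}^\beta$ for $L$ large. So each event shares a variable with at most $CL^{n\beta}$ others. The Lov\'asz local lemma \cite[Chapter~5]{AS} states that finitely many events of probability at most $\pi$, each independent of the family of all but $D$ of the others, can be avoided simultaneously if $e\pi(D+1)\le1$. It applies once $K$ is large, and gives $F_i$.

Put $F'=F_T$. For $L$ large we have $\|F'-F\|_\infty\le2$. By~\eqref{eq:mass}, at most $K$ points of $\mathcal N$ are mapped into any ball of radius $\eps^\beta$. Each point of $Z$ lies within $\eps$ of a point of $\mathcal N$, and their images lie within $\Lambda\eps^\beta$ of each other. So $F'$ has multiplicity at most $M_0=C(1+\Lambda)^nK$ at scale $\eps$.
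\end{proof}

\subsection{Separating the sheets}

\begin{lem}\label{lem:separate}
There are constants $\Lambda'$ and $c$ with the following property. If $\Lip F\le\Lambda r^{\beta-1}$ and $F$ has multiplicity at most $M_0$ at scale $r$, then there is a map $F'$ with $\|F'-F\|_\infty\le\Lambda'r^\beta$ and
\begin{equation}\label{eq:sep}
\Lip F'\le\Lambda'r^{\beta-1},\qquad |F'(x)-F'(x')|\ge cr^\beta\ \text{ whenever }d_Z(x,x')\ge r.
\end{equation}
\end{lem}

\begin{proof}
Assume $r=1$ and put $\rho=1/(4C_0)$. Let $(U_v)$ be a cover by nonempty sets given by (ii) at scale $\rho$, and choose $x_v\in U_v$. Normalizing the functions $\max(0,\rho/2-d_Z(\cdot,U_v))$ gives a $C$-Lipschitz partition of unity $(\varphi_v)$. Its supports have diameter at most $1/2$, and at most $d+1$ of its members are nonzero at each point. By (i) and (ii), a unit ball of $Z$ contains $x_v$ for at most $C$ indices $v$. By the multiplicity bound, a unit ball of $\RR^n$ therefore contains $F(x_v)$ for at most $C$ indices.

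Put $D=5(\Lambda+1)$. We choose points $y_v\in B(F(x_v),1)$ one after the other. We require $y_v$ to be at distance at least $c_1$ from every affine subspace spanned by at most $n$ earlier points lying within $D+1$ of $F(x_v)$. There are at most $C$ such subspaces and all are proper, so this is possible for some constant $c_1$, by comparing volumes.

Set $F'=\sum_v\varphi_vy_v$. If $\varphi_v(x)\ne0$ then $|y_v-F(x)|\le\Lambda+1$, whence $\|F'-F\|_\infty\le\Lambda+1$. This gives the Lipschitz bound for $d_Z(x,x')\ge1$. For $d_Z(x,x')\le1$ it follows from
$$F'(x)-F'(x')=\sum_v\big(\varphi_v(x)-\varphi_v(x')\big)\big(y_v-F(x)\big).$$

Suppose that $d_Z(x,x')\ge1$ and $|F'(x)-F'(x')|\le1$. No $\varphi_v$ is nonzero at both points, and at most $2d+2\le n+1$ are nonzero at one of them. The corresponding points $y_v$ lie within $D$ of each other, and each is at distance at least $c_1$ from the span of the earlier ones. They thus span a simplex whose diameter is bounded above and whose volume is bounded below. So each of them is at distance at least some constant $c_2$ from the span of all the others. Finally, $F'(x)-F'(x')=\sum a_vy_v$, where $\sum a_v=0$ and some $a_v$ is at least $1/(d+1)$. Hence $|F'(x)-F'(x')|\ge c_2/(d+1)$.
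\end{proof}

\subsection{Proofs of Theorems~\ref{thm:assouad} and~\ref{thm:general}}

\begin{proof}[Proof of Theorem~\ref{thm:assouad}]
As explained above, we may assume that $Z$ is finite and satisfies (i) and (ii) with $0<Q<n\beta$. Choose a constant $\eta$ so small that
$$\eta^\beta\le1/2,\qquad \Lambda'\le\eta^{\beta-1},\qquad (2+\Lambda')\eta^\beta\le c/8.$$
Let $\eps$ be given by Lemma~\ref{lem:spread} for $M=C_0\eta^{-Q}$. Choose $r_0>\diam Z$ and put $r_j=(\eps\eta)^jr_0$. We construct maps $F_j$ satisfying~\eqref{eq:sep} at scale $r_j$, starting with $F_0=0$.

Given $F_j$, we have $\Lip F_j\le(\eta r_j)^{\beta-1}$. Moreover, a set that $F_j$ maps into a ball of radius $(\eta r_j)^\beta$ has diameter less than $r_j$. So $F_j$ has multiplicity at most $M$ at scale $\eta r_j$. Applying Lemma~\ref{lem:spread} and then Lemma~\ref{lem:separate}, we obtain $F_{j+1}$ with $\|F_{j+1}-F_j\|_\infty\le cr_j^\beta/8$.

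The limit $F$ satisfies $\|F-F_j\|_\infty\le cr_j^\beta/4$. If $r_{j+1}\le d_Z(x,x')<r_j$, then
$$\tfrac c2\,r_{j+1}^\beta\le|F(x)-F(x')|\le(\Lambda'+c)\,r_j^\beta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $d<n$, the group $G$ is not quasi-isometric to $\Hy^{n+1}_\RR$. The condition is therefore necessary by Proposition~\ref{prop:obstr}.

For the converse, recall from \cite[Corollary~2.6]{CCMT} that $G$ acts properly and cocompactly on a proper geodesic hyperbolic space $X$. For such a space, the Nagata dimension of a visual metric on $\bd X$ equals the topological dimension~\cite{BL}; for bounded spaces it is called capacity dimension there. Nagata dimension is invariant under quasisymmetries \cite[Theorem~1.2]{LS}. Choose a metric of Assouad dimension less than $n$ that is quasisymmetrically equivalent to a visual metric. Theorem~\ref{thm:assouad}, with $\beta$ close to $1$, gives a quasisymmetric embedding of $\bd X$ into $S^n$.

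As $G$ is non-elementary and cocompact, every point of $X$ is uniformly close to the centre of an ideal triangle. Hence $X$ is visual and $\bd X$ is uniformly perfect. Under these assumptions, a quasisymmetric embedding of $\bd X$ into the boundary of a geodesic hyperbolic space extends to a quasi-isometric embedding of $X$; see \cite[\S7.2]{BuS} or~\cite{BoS}.
\end{proof}

\section{Folding thick embeddings}\label{sec:thick}

\subsection{Basic features of thick embeddings}

Let $\Sigma$ be a complete Riemannian manifold, possibly disconnected, and let $M$ be a Riemannian manifold with $k=\dim M-\dim\Sigma\ge1$. A \textbf{$(C,a)$-thick embedding} of $\Sigma$ into $M$ is an injective smooth map
$$E\colon\Sigma\times(-a,a)^k\longrightarrow M\quad\text{with}\quad \|DE\|\le C,\quad\|(DE)^{-1}\|\le C,\quad\|\nabla DE\|\le C/a.$$
Its \textbf{core} is $e=E(\cdot,0)$, and $a$ is its \textbf{width}.

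The following operations will be used freely. The width can be decreased by restriction. Multiplying all lengths in $\Sigma$ and $M$ by a constant multiplies the width by that constant. The width can be increased by a bounded factor at the expense of $C$, by rescaling the cube. Finally, if $P$ is a $(C',a')$-thick embedding into $\Sigma\times(-a,a)^k$ with $a'\le a$, then $E\circ P$ is $(C'',a')$-thick, where $C''$ depends only on $C$ and $C'$.

By lifting paths, one sees that
\begin{equation}\label{eq:lift}
E\big(B((x,s),\rho)\big)\supseteq B\big(E(x,s),\rho/C\big)\qquad\text{for }\rho\le a-\|s\|_\infty .
\end{equation}
Since $E$ is injective, it follows that
\begin{equation}\label{eq:far}
d(x,x')\ge a\quad\Longrightarrow\quad d\big(e(x),e(x')\big)\ge a/C.
\end{equation}
Here, points in different components of $\Sigma$ are at infinite distance.

We need a way to say that data vary slowly at small scales. Let $M$ be a simply connected nilpotent Lie group with a chosen left-invariant frame. A function or tensor field on $M$ is \textbf{$B$-bounded} if its coefficients in the frame, their derivatives along the frame up to order $10$, and the structure constants of the frame are all bounded by $B$. For a Riemannian metric we also require the inverse matrix to be bounded by $B$.

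\subsection{Compressing a hypersurface}

\begin{prop}\label{prop:crush}
For all $n$ and $C$ there is $C'$ with the following property. Let $M$ be a simply connected nilpotent Lie group of dimension $n$. Let $g_0,g_1$ be $B$-bounded metrics on $M$ with
$$g_0\ge2g_1,\qquad \vol_{g_0}\le J\vol_{g_1}.$$
Let $a\le a_0(n,C,B)$, and let $E$ be a $(C,a)$-thick embedding of a Riemannian $(n-1)$-manifold $\Sigma$ into $(M,g_0)$.

Then there is a $(C',a/J)$-thick embedding $E'$ of the same Riemannian manifold $\Sigma$ into $(M,g_1)$. Its image lies in that of $E$, and $d_{g_0}(E'(x,s),e(x))\le C'a$ for all $x$ and $s$.
\end{prop}

The essential feature is that $C'$ depends neither on $J$ nor on $B$. We first treat a compression in a single direction. It is convenient to rescale so that the width is $1$ both before and after the compression.

\begin{lem}\label{lem:crush}
For all $n$ and $C$ there is $C'$ with the following property. Let $M$ be as above. Let $g$ be a metric, $X$ a unit vector field and $t\ge1$ a function on $M$, all of them $B$-bounded. Let $g'$ be obtained from $g$ by multiplying lengths by $t$ in the hyperplanes $X^\perp$. Let $R\ge R_0(n,C,B)$, let $E$ be a $(C,1)$-thick embedding of an $(n-1)$-manifold $(\Sigma,\gamma)$ into $(M,R^2g)$, and put $\tau=t\circ e$.

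Then there is a $(C',1)$-thick embedding $E'$ of $(\Sigma,\tau^2\gamma)$ into $(M,R^2g')$. Its image lies in that of $E$, and $d_{R^2g}(E'(x,s),e(x))\le C'$.
\end{lem}

\begin{proof}
Lengths refer to $R^2g$ unless stated otherwise. We renormalize $X$ to have unit length for this metric, and denote its flow by $\phi_\sigma$. Constants in $O(\cdot)$ depend only on $n$ and $C$. The symbol $o(1)$ denotes a quantity tending to $0$ as $R\to\infty$, at a rate depending only on $n,C,B$. Since $t\le B$, we have $t\cdot o(1)=o(1)$.

Every point of $M$ is the centre of a flow box $x=(x_1,x')$, defined on the Euclidean ball of radius $10$, in which $X=\partial_1$. We choose it so that the metric and the function $t$ differ from the Euclidean metric and from a constant $t_0$ by $o(1)$ in the $C^3$ norm.

Let $\Omega$ be the image of $E$, and write $E^{-1}=(\pi,s)\colon\Omega\to\Sigma\times(-1,1)$. The first and second derivatives of $\pi$ and $s$ are $O(1)$. By~\eqref{eq:lift}, the open $1/(2C)$-neighbourhood of $\Omega'=\{|s|\le1/2\}$ lies in $\Omega$. Fix $\delta>0$ small in terms of $n$ and $C$, and then $r>0$ small in terms of $n,C,\delta$.

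\medskip\noindent\emph{Step 1: making the hypersurface transverse to $X$.}
Let $(p_i)$ be a maximal $r$-separated subset of $M$, and let $x^{(i)}$ be the flow box at $p_i$. Choose $\delta_i\in\{\delta,3\delta\}$, in such a way that
$$\big|\,|Xs(p_i)|-\delta_i\big|\ge\delta\qquad\text{if }p_i\in\Omega.$$
Define $u_i=\delta_i\|x^{(i)}\|_1$ on the set $D_i=\{\|x^{(i)}\|_1<7nr\}$, and let $u$ be the pointwise minimum of those $u_i$ that are defined. We have $0\le u\le6n\delta r$, so $u_i>u$ near the boundary of $D_i$. Hence $u$ is $4n\delta$-Lipschitz.

We claim that for $0<w\le1/4$, every unit segment of an orbit of $X$ meets the set
$$Z_w=\{y\in\Omega:\ |s(y)-u(y)|\le w\}\subseteq\Omega'$$
in a set of length $O(w)$. It suffices to consider a segment $I$ of length $r$ that meets $Z_w$. The number of sets $D_i$ meeting $I$ is bounded in terms of $n$. For each of them, $p_i\in\Omega$, and $Xs$ differs from $Xs(p_i)$ by at most $\delta/2$ on $I$, by the choice of $r$. On each side of the hypersurface $\{x_1^{(i)}=0\}$, the derivative $X(s-u_i)=Xs\mp\delta_i$ therefore has constant sign and absolute value at least $\delta/2$. So $|s-u_i|\le w$ on a subset of $I\cap D_i$ of length at most $8w/\delta$. At each point $u$ equals some $u_i$, and the claim follows.

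\medskip\noindent\emph{Step 2: smoothing at scale $1/t$.}
Mollify $u$ at scale $1/t_0$ in a family of flow boxes of bounded overlap, and patch the results by a partition of unity at unit scale. This gives a smooth function $\tilde u$ with
$$|\tilde u-u|\le c_n\delta/t,\qquad|\nabla\tilde u|\le c_n\delta,\qquad|\nabla^2\tilde u|\le c_n\delta t,$$
where $c_n$ depends only on $n$. By the choice of $\delta$ we have $|\tilde u-u|\le1/(30t)$, $|\tilde u|\le1/20$ and $|\nabla(\tilde u\circ E)|\le1/2$. The map
$$\big(\pi,\ 10\,(\tau\circ\pi)\,(s-\tilde u)\big)\colon\Omega\longrightarrow\Sigma\times\RR$$
is therefore a diffeomorphism onto an open set containing $\Sigma\times(-1,1)$. Let $\tilde E$ be its inverse on $\Sigma\times(-1,1)$.

On $\Omega$ we have $\tau\circ\pi=t+o(1)$, and the first two derivatives of $t$ and $\tau$ are $o(1)$. The map $(\pi,s-\tilde u)$ has first derivative $O(1)$, with inverse $O(1)$, and second derivative $O(t)$. Multiplying all lengths by $t$ makes the second derivative $O(1)$. Thus $\tilde E$ is an $(O(1),1)$-thick embedding of $(\Sigma,\tau^2\gamma)$ into $(M,t^2R^2g)$. On its image, $|t(s-\tilde u)|<1/8$.

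\medskip\noindent\emph{Step 3: inflating along $X$.}
Let $\chi\colon\RR\to[0,1]$ be a fixed smooth function, equal to $1$ on $[-1/8,1/8]$ and supported in $[-1/6,1/6]$. Put
$$b=t\,\chi\big(t(s-\tilde u)\big)$$
on $\Omega$, and $b=0$ elsewhere. This is a smooth function, equal to $t$ on the image of $\tilde E$. Within a flow box, $\supp b\subseteq Z_{1/(4t_0)}$. By Step 1, every unit orbit segment meets $\supp b$ in a set of length $O(1/t_0)$. In particular, the integral of $b$ over such a segment is $O(1)$. Choose $0<\eps<1$, depending only on $n$ and $C$, such that $\eps$ times any of these integrals is less than $1/(2C)$. Define
$$h(y)=\eps\int_0^1(1-\sigma)\,b(\phi_{-\sigma}y)\,d\sigma,\qquad \Psi(y)=\phi_{h(y)}(y).$$
Then $0\le h<1/(2C)$. Integration by parts gives $Xh=\eps b-\eps\int_0^1b\circ\phi_{-\sigma}\,d\sigma$, so that
\begin{equation}\label{eq:speed}
\tfrac12+\eps b\le1+Xh\le1+\eps b .
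\end{equation}
Hence $\Psi$ is a local diffeomorphism that maps each orbit of $X$ bijectively to itself. It is thus a diffeomorphism of $M$.

We estimate $\Psi$ as a map from $(M,t^2R^2g)$ to $(M,R^2g')$, at a point where $b=t$. Take the flow box centred at this point. Use the coordinates $\xi=t_0x$ in the source and $(x_1,t_0x')$ in the target. Both metrics are then Euclidean up to $o(1)$, and $\Psi$ reads
$$(\xi_1,\xi')\longmapsto(\xi_1/t_0+h,\ \xi').$$
By~\eqref{eq:speed}, the $\xi_1$-derivative of the first component lies between $\eps$ and $2$. The first and second $\xi$-derivatives of $b$ are $O(t_0)$, and they vanish outside $\supp b$. Differentiating under the integral sign, we find that the first and second $\xi$-derivatives of $h$ are $O(t_0)\cdot O(1/t_0)=O(1)$. So $D\Psi$, its inverse and $\nabla D\Psi$ are $O(1)$ on the image of $\tilde E$.

It follows that $E'=\Psi\circ\tilde E$ is $(O(1),1)$-thick. The point $\tilde E(x,\cdot)$ lies in $\Omega'$, within distance $C$ of $e(x)$, and $\Psi$ moves it by less than $1/(2C)$. This gives the last two assertions.
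\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crush}]
The difference $g_1^{-1}-g_0^{-1}$ of the dual metrics is at least $g_0^{-1}$. The columns of the square root of its matrix are nowhere vanishing vector fields $V_1,\dots,V_n$ with
$$g_1^{-1}=g_0^{-1}+\sum_{j=1}^nV_j\otimes V_j.$$
Define metrics $h_j$ by $h_0=g_0$ and $h_j^{-1}=h_{j-1}^{-1}+V_j\otimes V_j$, so that $h_n=g_1$. The metric $h_j$ is obtained from $h_{j-1}$ by dividing lengths in the direction $V_j$ by
$$t_j=\big(1+h_{j-1}(V_j,V_j)\big)^{1/2},$$
leaving the orthogonal hyperplane unchanged. Put $T_j=t_1\cdots t_j$ and $G_j=T_j^2h_j$, with $T_0=1$. Then $G_j$ is obtained from $G_{j-1}$ by multiplying lengths by $t_j$ in $V_j^\perp$. Moreover $T_n=\vol_{g_0}/\vol_{g_1}\le J$. All these data are bounded in terms of $n$ and $B$.

Let $\gamma$ be the metric of $\Sigma$ and put $R=1/a$. After rescaling, $E$ is a $(C,1)$-thick embedding $E_0$ of $(\Sigma,R^2\gamma)$ into $(M,R^2G_0)$. Apply Lemma~\ref{lem:crush} $n$ times. We obtain nested thick embeddings $E_1,\dots,E_n$ with cores $e_1,\dots,e_n$. The last one is an $(O(1),1)$-thick embedding of $(\Sigma,R^2\tau^2\gamma)$ into $(M,R^2T_n^2g_1)$, where $\tau=\prod_j t_j\circ e_{j-1}$.

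Since $G_j\ge g_0$, the points $e_j(x)$ and $E_n(x,s)$ lie within $g_0$-distance $O(a)$ of $e(x)$. Hence $\tau(x)=T_n(E_n(x,s))+o(1)$. Furthermore, the first two derivatives of $\tau$ and $T_n$ in the rescaled metrics are $o(1)$. We may therefore remove the conformal factors on both sides by setting
$$E'(x,s)=E_n\big(x,\tfrac12R\tau(x)s\big),\qquad|s|<a/J.$$
As a map from $(\Sigma,\gamma)\times(-a/J,a/J)$ to $(M,g_1)$, it has first derivative $O(1)$, with inverse $O(1)$. Its second derivative is $O(RT_n)=O(J/a)$.
\end{proof}

\subsection{Higher codimension}

In the rest of this section, $N$ is a simply connected nilpotent Lie group of dimension $n-k$, where $1\le k<n$.

\begin{cor}\label{cor:fold}
There is $C_1=C_1(n)$ with the following property. Let $\gamma_0,\gamma_1$ be $B$-bounded metrics on $N$ with $\gamma_0\ge2^k\gamma_1$ and $\vol_{\gamma_0}\le J\vol_{\gamma_1}$. Let $q\ge1$ be an integer and let $a\le a_1(n,B)$.

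Then there is a $(C_1,a(qJ)^{-1/k})$-thick embedding of the disjoint union of $q$ copies of $(N,\gamma_0)$ into $(N,\gamma_1)\times(-a,a)^k$. On each copy, its core maps $x$ within $C_1a$ of $(x,0)$.
\end{cor}

\begin{proof}
Write $\gamma_1=\gamma_0(S\cdot,\cdot)$ and put $\gamma^{(j)}=\gamma_0(S^{j/k}\cdot,\cdot)$ for $0\le j\le k$. Then $\gamma^{(j-1)}\ge2\gamma^{(j)}$, and the ratio of their volume forms is at most $J^{1/k}$. Apply Proposition~\ref{prop:crush} to $M=N\times\RR$ with the metrics $\gamma^{(j-1)}+2\,ds^2$ and $\gamma^{(j)}+ds^2$, taking for $E$ the inclusion of $(N,\gamma^{(j-1)})\times(-a,a)$. We obtain thick embeddings
$$P_j\colon(N,\gamma^{(j-1)})\times(-a',a')\longrightarrow(N,\gamma^{(j)})\times(-a,a),\qquad a'=\frac{a}{\sqrt2\,J^{1/k}},$$
with constants depending only on $n$.

Let $P_j$ act on $N$ and on the $j$-th interval factor, and compose these $k$ maps. The result is a thick embedding of $(N,\gamma_0)$ of width $a'$. Finally, $(-a',a')^k$ contains $q$ disjoint open cubes of side $a'q^{-1/k}$. Restrict to these cubes and rescale them by a bounded factor.
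\end{proof}

Repeated folding would increase the constants indefinitely. The next lemma brings any constant back to a universal one, at the cost of a loss of width.

\begin{lem}\label{lem:reset}
There is $C_2=C_2(n)\ge2$, and for every $C$ there are $0<\eta<1$ and $\mu\ge1$ depending only on $n$ and $C$, with the following property. Let $\gamma$ be a left-invariant metric on $N$. Let $a$ be so small that $a^{-2}\gamma$ has a left-invariant orthonormal frame with structure constants bounded by $1$. Let $E$ be a $(C,a)$-thick embedding of $(N,\gamma)$ into a Riemannian $n$-manifold $M$.

Then there is a $(C_2,\eta a)$-thick embedding of $(N,\mu^2\gamma)$ into $M$ whose image lies in that of $E$, and whose core is within $a/(10C)$ of $e$.
\end{lem}

\begin{proof}
By scaling we may assume $a=1$. Let $m$ be the pull-back by $E$ of the metric of $M$. In the left-invariant orthonormal frame of $N\times\RR^k$, its matrix has eigenvalues in $[C^{-2},C^2]$ and first derivatives bounded in terms of $n$ and $C$. Convolve the matrix $m(x,0)$ with a bump function on $N$ of small support. This gives a field $\tilde m(x)$ of inner products, within a factor $1.01$ of $m(x,0)$, which is $B$-bounded for some $B=B(n,C)$.

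Let $\gamma_1$ be the restriction of $\tilde m$ to $TN$. Applying the Gram--Schmidt process to the frame, we obtain vectors $\nu_1(x),\dots,\nu_k(x)$ in the Lie algebra of $N\times\RR^k$ that are $\tilde m$-orthonormal and $\tilde m$-orthogonal to $TN$. Define
$$T(x,s)=(x,0)\cdot\exp\Big(\sum_j s_j\nu_j(x)\Big).$$
Along $s=0$, the derivative of $T$ is an isometry from $\gamma_1+|ds|^2$ to $\tilde m$. The first two derivatives of $T$ are bounded in terms of $n$ and $C$ for $|s|\le1$. By the inverse function theorem, $T$ is injective on balls of a uniform radius centred on $N\times\{0\}$. Since it moves $(x,s)$ by $O(|s|)$, it is injective on $N\times(-\eta_1,\eta_1)^k$ for some $\eta_1=\eta_1(n,C)$. After decreasing $\eta_1$, the map $E\circ T$ is a $(2,\eta_1)$-thick embedding of $(N,\gamma_1)$ with core $e$.

Put $\mu^2=2^{n+1}C^2$, so that $\mu^2\gamma\ge2^k\gamma_1$. Apply Corollary~\ref{cor:fold} to the metrics $\mu^2\gamma$ and $\gamma_1$, with $q=1$ and with a width at most $\eta_1$ that is small enough in terms of $n$ and $C$. Composing with $E\circ T$ gives the required embedding. Its constant depends only on $C_1$, hence only on $n$.
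\end{proof}

\section{Embedding amenable hyperbolic groups}\label{sec:amen}

\begin{prop}\label{prop:model}
Let $H\rtimes_\alpha\ZZ$ be a model group as in~\eqref{eq:model}, with $N\ne1$. Suppose that
$$1<\kappa<\lambda,\qquad q\,|\det A|<\kappa^n.$$
Then there is a map $\Phi\colon H\to\RR^n$ with $|\Phi(z)-\Phi(z')|\asymp\kappa^{-\ell(z^{-1}z')}$.
\end{prop}

For a Carnot group, we may take $q=1$, $\kappa=2^\beta$, and for $A$ the dilation of ratio $2$. This gives the statement on snowflakes made after Corollary~\ref{cor:rankone}.

\begin{proof}
Let $d=\dim N$ and $k=n-d$. We have $k\ge1$, because $\kappa^d<|\det A|<\kappa^n$. Fix a left-invariant metric $\gamma$ on $N$ and let $M=(N,\gamma)\times\RR^k$.

We first choose the constants. Let $C_*\ge 2$ be a thickness constant for the composition of a $C_1$-thick embedding followed by a $C_2$-thick one; it depends only on $n$. Let $\eta$ and $\mu$ be given by Lemma~\ref{lem:reset} for $C=C_*$, and put $\eta'=\min\big(\eta,1/(10C_1C_2C_*)\big)$. For an integer $p\ge1$, set
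$$\gamma_j=\kappa^{-2pj}(A^{pj})^*\gamma,\qquad J=|\det A|^p\kappa^{-pd}.$$
Thus $\vol_{\gamma_1}=J\vol_\gamma$. We choose $p$ so large that
\begin{equation}\label{eq:p}
\kappa^p\ge5,\qquad\gamma_1\ge2^k\mu^2\gamma,\qquad\eta'(q^pJ)^{-1/k}\ge\kappa^{-p}.
\end{equation}
The second condition can be met because $\kappa<\lambda$, and the third because $q|\det A|<\kappa^{d+k}$. Finally, choose $a>0$ so small that Lemma~\ref{lem:reset} applies to $\gamma$, and that Corollary~\ref{cor:fold} applies to the pair $\gamma_1$, $\mu^2\gamma$. Put $a_j=\kappa^{-pj}a$.

Consider a $(C_*,a)$-thick embedding $E$ of $(N,\gamma)$ into any Riemannian $n$-manifold. Lemma~\ref{lem:reset} and restriction give a $(C_2,\eta'a)$-thick embedding of $(N,\mu^2\gamma)$. Compose it with the embedding of $q^p$ copies of $(N,\gamma_1)$ given by Corollary~\ref{cor:fold}. By~\eqref{eq:p}, we obtain a $(C_*,a_1)$-thick embedding of these $q^p$ copies. Its image lies in that of $E$, and its core is within $a/(5C_*)$ of $e$. Since $A^{pj}$ is a homothety of ratio $\kappa^{pj}$ from $(N,\gamma_j)$ to $(N,\gamma)$, the same construction passes from $(\gamma_j,a_j)$ to $(\gamma_{j+1},a_{j+1})$ for every $j$.

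Let $\mathcal O=(\ZZ/q\ZZ)[\![u]\!]$ and $\Sigma_j=(N,\gamma_j)\times(\mathcal O/u^{pj}\mathcal O)$. Start with the inclusion $E_0$ of $\Sigma_0\times(-a,a)^k$ into $M$, and apply the construction to each component in turn. We obtain $(C_*,a_j)$-thick embeddings $E_j$ of $\Sigma_j$ into $M$. They are injective across components because their images are nested. Regard their cores $e_j$ as maps on $N\times\mathcal O$. These converge uniformly to a map $\Phi$, and
$$d_M(\Phi,e_j)\le\sum_{i\ge j}\frac{a_i}{5C_*}\le\frac{a_j}{4C_*}.$$

Let $z,z'\in N\times\mathcal O$. If their images in $\Sigma_j$ are at distance less than $a_j$, then $d_M(\Phi(z),\Phi(z'))\le(C_*+1)a_j$. Otherwise $d_M(\Phi(z),\Phi(z'))\ge a_j/(2C_*)$, by~\eqref{eq:far}. The first case occurs exactly when $\alpha^{-pj}(z^{-1}z')$ belongs to $B_\gamma(1,a)\times\mathcal O$, which is a relatively compact identity neighbourhood in $H$. So for some constant $c$, the first case occurs if $pj\le\ell(z^{-1}z')-c$, and the second if $pj\ge\ell(z^{-1}z')+c$. Therefore
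$$d_M\big(\Phi(z),\Phi(z')\big)\asymp\kappa^{-\ell(z^{-1}z')}$$
for $z,z'$ close to the identity. Compose $\Phi$ with a bi-Lipschitz chart of $M$ at $\Phi(1)$ and apply Lemma~\ref{lem:extend}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amen}]
We may assume that $G$ is a model group. If $N$ is trivial, then $G$ is quasi-isometric to a regular tree, which embeds into $\Hy^2_\RR$. Assume $N\ne1$. The condition is necessary by Proposition~\ref{prop:obstr} and Lemma~\ref{lem:lower}. If $n>p(G)$, then $q|\det A|<\lambda^n$, so Proposition~\ref{prop:model} applies for $\kappa$ close to $\lambda$. We conclude by Lemma~\ref{lem:extend}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rankone}]
Let $k=\dim_\RR\KK$. The space $\Hy^m_\KK$ is quasi-isometric to a model group $G$ with $q=1$, where $A$ has the eigenvalue $2$ with multiplicity $k(m-1)$ and the eigenvalue $4$ with multiplicity $k-1$. Thus $p(G)=k(m+1)-2$. By Lemma~\ref{lem:lower}, the conformal dimension of $\bd G$ exceeds its topological dimension $km-1$, so $G$ is not quasi-isometric to a real hyperbolic space. Now apply Theorem~\ref{thm:amen} with $n=l-1$.
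\end{proof}

\section{A plane in the Heisenberg group}\label{sec:heis}

We identify $\Heis$ with $\RR^3$, endowed with the law
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'-xy'),$$
and we let $\Gamma=\ZZ^3$. The left-invariant frame $X=\partial_x$, $Y=\partial_y-x\partial_z$, $Z=\partial_z$ satisfies $[X,Y]=-Z$. It is dual to the coframe $dx$, $dy$, $\theta=dz+x\,dy$. Let $\delta_L(x,y,z)=(Lx,Ly,L^2z)$, and let $d_{cc}$ be the Carnot--Carath\'eodory distance for which $X,Y$ are orthonormal.

We shall use Proposition~\ref{prop:crush} to zoom in on a surface in $\Heis$. Zooming by a map with Lipschitz constant $\Lambda$ and Jacobian $j$ multiplies the width by a constant times $j/\Lambda^2$. For $\delta_L$ this ratio is exactly $1$, which leaves no room for the constant. We therefore begin by perturbing $\delta_L$.

\subsection{Shortening the centre}

\begin{lem}\label{lem:psi}
There is a volume-preserving diffeomorphism $\psi$ of $\Heis$, commuting with the left translations by $\Gamma$, such that $\sup|(\psi^*\theta)(Z)|<1$.
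\end{lem}

\begin{proof}
Consider the theta function
$$\sigma(x,y,z)=e^{-2\pi iz}\sum_{k\in\ZZ}e^{-\pi(x+k)^2+2\pi iky}.$$
It is $\Gamma$-invariant and satisfies $(X-iY)\sigma=0$ and $Z\sigma=-2\pi i\sigma$. It is the product of $e^{-2\pi iz-\pi x^2}$ and a nonzero entire function of $x-iy$. So its zeros lie over a discrete $\ZZ^2$-periodic subset of the plane. For small $b\ne0$, the function
$$\sigma'(x,y,z)=\sigma(x,y+b,z)\,\sigma(x,y-b,z)$$
therefore has no zero in common with $\sigma$. It is $\Gamma$-invariant and satisfies $(X-iY)\sigma'=0$ and $Z\sigma'=-4\pi i\sigma'$.

Write $v=\sigma+\sigma'=v_1+iv_2$, and let $V=v_1X+v_2Y$. The divergence of $V$ is the real part of $(X-iY)v$, so it vanishes. We have $\mathcal L_V\theta=v_1\,dy-v_2\,dx$. Hence $(\mathcal L_V\theta)(Z)=0$ and
$$P:=\tfrac12(\mathcal L_V^2\theta)(Z)=\tfrac12(v_1Zv_2-v_2Zv_1)=\tfrac12\operatorname{Im}(\bar v\,Zv).$$
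The average of $P$ over the circle $z\in\RR/\ZZ$ is
$$\overline P=-\pi\big(|\sigma|^2+2|\sigma'|^2\big)<0.$$

Let $w$ be the solution of $Zw=\overline P-P$ with zero average over each such circle; it is smooth and $\Gamma$-invariant. The vector field $W=wZ+(Yw)X-(Xw)Y$ has divergence $Zw+[X,Y]w=0$, and $(\mathcal L_W\theta)(Z)=Zw$. Let $\psi$ be the time-one map of $\eps V+\eps^2W$. It preserves volume, commutes with $\Gamma$, and satisfies
$$(\psi^*\theta)(Z)=1+\eps^2(P+Zw)+O(\eps^3)=1+\eps^2\overline P+O(\eps^3).$$
As $\Gamma\backslash\Heis$ is compact, any small $\eps>0$ will do.
\end{proof}

For a large integer $L$, put $f=\delta_L\circ\psi$ and $h=dx^2+dy^2+L^{-1}\theta^2$. In the $h$-orthonormal frame $(X,Y,\sqrt L\,Z)$, we have the block decompositions
$$Df=\begin{pmatrix}O(L)&O(L^{3/2})\\O(L^{3/2})&L^2(\psi^*\theta)(Z)\end{pmatrix},\qquad
(Df)^{-1}=\begin{pmatrix}O(L^{-1})&O(L^{-3/2})\\O(L^{-3/2})&O(L^{-2})\end{pmatrix}.$$
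We can thus fix $L$ and $c<1$ such that, with respect to $h$,
\begin{equation}\label{eq:f}
\|Df\|\le cL^2,\qquad\|(Df)^{-1}\|\le1/2,\qquad\det Df=L^4,\qquad cL>1.
\end{equation}
Since $\delta_L(\Gamma)\subseteq\Gamma$, the pull-back of $h$ by any positive power of $f$ is $\Gamma$-invariant. It is therefore $B$-bounded for some $B$.

We compare $f$ with $\delta_L$ by the classical argument for expanding maps~\cite{Sh}. Let $D>0$ be an upper bound for $d_{cc}(\psi(y),y)$. The maps $\delta_L^{-j}f^j$ and $\delta_L^{-j-1}f^{j+1}$ are within $d_{cc}$-distance $DL^{-j}$ of each other. They converge to a map $\Pi\colon\Heis\to\Heis$ satisfying
\begin{equation}\label{eq:Pi}
d_{cc}\big(\delta_L^j\Pi(y),f^j(y)\big)\le2D\qquad(y\in\Heis,\ j\ge0).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:CH2}}

Let $C_2$ be given by Lemma~\ref{lem:reset} for $n=3$, and let $C'$ be given by Proposition~\ref{prop:crush} for $C=C_2$. Let $\eta$ and $\mu$ be given by Lemma~\ref{lem:reset} for $C=C'$, and put $\eta_0=1/(16C_2C')$. Choose an integer $p\ge1$ so large that
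\begin{equation}\label{eq:p2}
\frac{\eta_0\,c^{-2p}}4\ge\frac1\eta,\qquad\frac{2^{-p}}{10C'\eta}\le\frac1{16C_2}.
\end{equation}
Set $\varphi=f^p$, $\Lambda=2(cL^2)^p$ and $\rho=\mu\Lambda$. By~\eqref{eq:f}, we have $\Lambda^2h\ge2\varphi^*h$, and the ratio of the volume forms of these metrics is $J=\Lambda^3L^{-4p}$. Finally, let $a>0$ be sufficiently small in terms of all these data.

The subgroup $\{x=0\}$, with the metric induced by $h$, is a Euclidean plane $(\RR^2,\gamma)$. The map $E_0(y,z,s)=(0,y,z)\exp(sX)$ is a $(2,a)$-thick embedding of it into $(\Heis,h)$. We construct inductively $(C_2,a)$-thick embeddings $E_j$ of $(\RR^2,\rho^{2j}\gamma)$ into $(\Heis,h)$ whose cores satisfy
\begin{equation}\label{eq:close}
d_h\big(\varphi^{-1}e_{j+1},e_j\big)\le a/(8C_2).
\end{equation}

Given $E_j$, restrict it to width $\eta_0a$ and multiply all lengths by $\Lambda$. Apply Proposition~\ref{prop:crush} with $g_0=\Lambda^2h$ and $g_1=\varphi^*h$. This moves the core by at most $C'\eta_0a=a/(16C_2)$ with respect to $h$. Composing with $\varphi$, we obtain a thick embedding of $(\RR^2,\Lambda^2\rho^{2j}\gamma)$ into $(\Heis,h)$, with constant $C'$ and width
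$$\Lambda\eta_0a/J=\eta_0a\,c^{-2p}/4\ge a/\eta.$$
Restrict it to width $a/\eta$ and apply Lemma~\ref{lem:reset}, whose smallness hypothesis is vacuous for an abelian group. This gives $E_{j+1}$ and moves the core by at most $a/(10C'\eta)$. Since $\varphi^{-1}$ is $2^{-p}$-Lipschitz, \eqref{eq:close} follows from~\eqref{eq:p2}.

By~\eqref{eq:close}, the maps $\varphi^{-j}e_j$ converge to a map $e_\infty\colon\RR^2\to\Heis$ such that $d_h(\varphi^je_\infty,e_j)\le a/(4C_2)$. Let $\xi,\xi'\in\RR^2$ satisfy $0<|\xi-\xi'|\le a$, and choose $j\ge0$ with $a\le\rho^j|\xi-\xi'|<\rho a$. By~\eqref{eq:far},
$$\frac a{2C_2}\le d_h\big(\varphi^je_\infty(\xi),\varphi^je_\infty(\xi')\big)\le(C_2\rho+1)a.$$

The map $f$ multiplies $h$-distances by at least $2$ and at most $cL^2$. So there is $j_0$, independent of $\xi$ and $\xi'$, such that the $h$-distance between $f^{pj+j_0}e_\infty(\xi)$ and $f^{pj+j_0}e_\infty(\xi')$ lies between $5D$ and a constant. The same is true of their $d_{cc}$-distance, because $d_h\le d_{cc}$ and both distances are proper and left-invariant. By~\eqref{eq:Pi}, the map $\Phi=\Pi\circ e_\infty$ satisfies
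$$d_{cc}\big(\Phi(\xi),\Phi(\xi')\big)\asymp L^{-pj}\asymp|\xi-\xi'|^\beta,\qquad\beta=\frac{p\log L}{\log\rho}<1.$$

Apply Lemma~\ref{lem:extend} to $\RR^2$ with the dilation of ratio $1/\rho$ and to $\Heis$ with $\delta_L^{-p}$. We obtain a bi-Lipschitz embedding of $(\RR^2,|\cdot|^\beta)$ into $\Heis$, and a quasi-isometric embedding of $\Hy^3_\RR$ into $\Hy^2_\CC$.

Finally, a quasi-isometric embedding of $\Hy^4_\RR$ into $\Hy^2_\CC$ would induce an embedding between two $3$-spheres. By invariance of domain, this would be onto, hence a quasisymmetric homeomorphism. That is impossible, since the boundary of $\Hy^2_\CC$ has conformal dimension at least $4$ by Lemma~\ref{lem:lower}. The same conclusion follows for $\Hy^l_\RR$ with $l>4$, which contains $\Hy^4_\RR$. \qed

\end{document}
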